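\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\newcommand{\td}{\operatorname{td}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\In}{\operatorname{In}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Oh}{\mathcal{O}}

\title{Treedepth has a Polynomial-Time Approximation Scheme\\ on Planar and Minor-Free Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The treedepth of a graph is the least height of an elimination forest.
Computing it is NP-hard even on planar graphs of maximum degree 3, and on general graphs it is NP-hard to approximate within any constant factor.
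For planar graphs on $n$ vertices, the best published approximation ratio in terms of $n$ is $\Oh(\log n)$.
We show that every ratio $1+\eps$ can be achieved in deterministic polynomial time, on planar graphs and on every class that excludes a fixed minor.
Unless $\mathrm{P}=\mathrm{NP}$, this covers all minor-closed classes that admit an approximation scheme, and the running time cannot also be polynomial in $1/\eps$.
\end{abstract}

\subsection*{AI Disclosure}
The proofs and the text of this paper were produced by Claude, an AI system.

\section{Introduction}
\emph{Treedepth} counts the rounds needed to erase a graph if each round may delete one vertex from every connected component.
In sparse matrix factorization it is the least possible height of an elimination tree, and so it measures how well the factorization can be parallelized.
Planar graphs are the classical inputs of this application.

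Treedepth can be computed efficiently on trees~\cite{schaffer}, and in time $2^{\Oh(\td(G)\tw(G))}n^{\Oh(1)}$ in general~\cite{reidl}, where $\tw$ denotes treewidth.
The problem is NP-hard~\cite{pothen}.
K\"uhn~\cite{kuehn} recently showed that it stays NP-hard, under Turing reductions, on planar graphs of maximum degree 3.
This raises the question of how close to the optimum one can get on planar graphs in polynomial time.

The standard approach is to remove balanced separators recursively~\cite{bghk}.
On graphs that exclude a minor, such separators can be approximated within a constant factor~\cite{fhl}, and the recursion then gives the ratio $\Oh(\log n)$.
Anand~\cite{anand} obtains the same ratio on all graphs.
Czerwi\'nski, Nadara and Pilipczuk~\cite{cnp} achieve the ratio $\Oh(\tw(G)\log^{3/2}\tw(G))$.
We know of no published constant ratio for planar graphs.
For general graphs, Bonnet, Neuen and Soko\l{}owski~\cite{bns} ruled out an approximation scheme, and Bonnet~\cite{bonnet} ruled out every constant ratio, assuming $\mathrm{P}\neq\mathrm{NP}$.
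Our result is the following.

\begin{theorem}\label{thm:main}
For every integer $h$ and every $\eps>0$ there is a deterministic polynomial-time algorithm that, given a $K_h$-minor-free graph $G$, computes an elimination forest of $G$ of height at most $(1+\eps)\td(G)$.
In particular, treedepth has a polynomial-time approximation scheme on planar graphs.
\end{theorem}

Assume $\mathrm{P}\neq\mathrm{NP}$.
Together with~\cite{bonnet}, Theorem~\ref{thm:main} gives a dichotomy for minor-closed classes: the class of all graphs admits no constant ratio, and every other one admits an approximation scheme.
By~\cite{kuehn} there is no fully polynomial scheme for planar graphs, since the choice $\eps=1/(n+1)$ would determine the treedepth exactly.

The proof has three ingredients.
The first is a family of tree decompositions in which each bag is described approximately by $\Oh(\log n)$ vertices, in the spirit of Arora's portals~\cite{arora}.
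It is a counterpart for vertex cuts of the low-treewidth metric embeddings of Cohen-Addad, Le, Pilipczuk and Pilipczuk~\cite{clpp} and of Le~\cite{le}.
Le's paper is the closest earlier work.
Balls of a fixed small measure, level sets of a ratio of distances, and the use of minimax all appear there.
We combine them with the separator argument of Alon, Seymour and Thomas~\cite{ast}.

These decompositions can control a constant number of cuts at once, whereas an elimination forest has many branches, all of which must be short.
The other two ingredients close this gap.
The second is a sequence of deletion sets, called \emph{markers}, which estimate the treedepth of a vertex set up to an error proportional to the size of its neighborhood.
The third makes this error an arbitrarily small fraction of that size.
It passes from one partial elimination forest to another so slowly that no branch pays much for the change.

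Section~\ref{sec:def} fixes notation, and Section~\ref{sec:construction} constructs the decompositions.
Section~\ref{sec:proof} proves Theorem~\ref{thm:main}.
Open problems are collected in Section~\ref{sec:conclusion}.

\section{Definitions and Simple Observations}\label{sec:def}
We fix $h$ and a rational $\eps\in(0,1]$.
Throughout, $G$ is a simple $K_h$-minor-free graph with vertex set $V$ and $n\geq2$ vertices.
We assume that $G$ is connected, since components can be treated separately.
For $C\subseteq V$, let $N(C)$ be the set of vertices outside $C$ with a neighbor in $C$, and let $N[C]:=C\cup N(C)$.
We identify a vertex set with the subgraph it induces.
For a function $f$ on vertices, $f(C)$ is the sum of its values on $C$.

\paragraph*{Elimination Forests}
An \emph{elimination forest} for $C$, or simply a \emph{forest for $C$}, is a rooted forest $F$ on $C$ in which one end of every edge of $G[C]$ is an ancestor of the other.
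Roots have \emph{depth} 1, the \emph{height} is the maximum depth, and $\td(C)$ is the minimum height of a forest for $C$.
We write $F_v$ for the set consisting of $v$ and its descendants.
There is always an optimal forest in which every $F_v$ is connected.

We use three operations without further comment.
A forest for $C$ restricts to a forest of no larger height for any subset of $C$.
Forests for disjoint, non-adjacent sets can be placed side by side.
A forest for $C\setminus X$ yields a forest for $C$ that is higher by at most $|X|$; we refer to this as \emph{deleting} $X$.

\paragraph*{Sparsity}
By a theorem of Mader~\cite{mader}, there is an integer $a=a(h)\geq1$ such that every $K_h$-minor-free graph $H$ has at most $a|V(H)|$ edges.
Hence every minor of $G$ is $2a$-degenerate and has an orientation with out-degrees at most $2a$.
The following consequence is standard, see for example~\cite{gajarsky}.

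\begin{observation}\label{obs:sparse}
Let $B\subseteq V$, and let $D$ range over the components of $G-B$.
\begin{enumerate}
\item The sum of $|N(D)|$ over all $D$ with $|N(D)|\geq2a$ is at most $2a|B|$.
\item There are at most $(a+4^a)|B|$ distinct non-empty sets $N(D)$.
\end{enumerate}
\end{observation}
\begin{proof}
Let $\Sigma$ be the sum in the first statement.
It has at most $\Sigma/(2a)$ terms.
Contracting the corresponding components shows $\Sigma\leq a|B|+\Sigma/2$.

For the second statement, start with the graph $G[B]$ and consider the components in turn.
If $N(D)$ contains a non-adjacent pair, use $D$ to add one such edge.
The resulting graph is a minor of $G$, so at most $a|B|$ components are used.
The neighborhood of every other component is a clique in it, and by degeneracy it has at most $4^a|B|$ non-empty cliques.
\end{proof}

\paragraph*{Labelings}
Let $\Lambda$ be a finite set of labels with a symmetric and reflexive \emph{compatibility} relation.
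A labeling $\sigma\colon V\to\Lambda$ is \emph{proper} on a subgraph if the ends of each of its edges have compatible labels.
It is \emph{$x$-simple} if there is a set $X$ of at most $x$ vertices such that $\sigma$ is constant on each component of $G-X$.
A \emph{counting constraint} is given by a set $R\subseteq V\times\Lambda$ and a number $y$.
It requires that at most $y$ vertices $v$ satisfy $(v,\sigma(v))\in R$.
Lower bounds can be expressed by complementing $R$.

\section{Construction}\label{sec:construction}
We want tree decompositions on whose bags a simple labeling can be guessed in polynomial time.
The bags may be large.
However, each vertex of a bag is assigned to one of a few centers, and we guess only the labels of these.

\begin{definition}
A \emph{centered decomposition} is a tree decomposition of $G$ with bags $\beta(\nu)$, indexed by the nodes $\nu$ of a rooted binary tree, together with maps $c_\nu\colon\beta(\nu)\to V$.
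Every edge of $G$ must lie in the bag of some leaf, and $c_\nu$ must be the identity if $\nu$ is a leaf.
The vertices in the image of $c_\nu$ are the \emph{centers} of $\nu$.

A \emph{link} is a triple $(v,\nu,\nu')$ where $\nu'$ is a child of $\nu$, the vertex $v$ lies in both bags, and $c_\nu(v)\neq c_{\nu'}(v)$.
These two centers are the \emph{ends} of the link.
A set $X\subseteq V$ \emph{breaks} the link unless both ends lie in one component of $G-X$.
\end{definition}

\begin{theorem}\label{thm:list}
For every fixed $\delta\in(0,1]$ one can compute in polynomial time a list of centered decompositions with $\Oh(\log n)$ centers per node, such that for every $X\subseteq V$ some member of the list has at most $\delta|X|$ links broken by $X$.
\end{theorem}

We first derive the two corollaries through which Section~\ref{sec:proof} uses this theorem.
In each decomposition, fix for every vertex a leaf whose bag contains it, called its \emph{home}.

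\begin{corollary}\label{cor:solver}
Fix $\Lambda$, $\delta$ and a number of counting constraints.
There is a polynomial-time algorithm that, given the constraints and a number $x$, either fails or returns a labeling $\sigma$ and a set $Y$ with $|Y|\leq\delta x$, such that $\sigma$ satisfies the constraints and is proper on $G-Y$.
It does not fail if some $x$-simple labeling that is proper on $G$ satisfies the constraints.
\end{corollary}
\begin{proof}
Try each decomposition of the list.
We look for a labeling $\pi_\nu$ of the centers of each node $\nu$.
It gives each $v\in\beta(\nu)$ the \emph{local label} $\pi_\nu(c_\nu(v))$.
Let $\sigma(v)$ be the local label of $v$ at its home.
A \emph{conflict} consists of a vertex and two adjacent nodes at which it has different local labels.
We require that the local labeling of each leaf bag is proper, that $\sigma$ satisfies the constraints, and that there are at most $\delta x$ conflicts.

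This can be decided by dynamic programming.
The state at $\nu$ consists of $\pi_\nu$, the number of conflicts in the subtree of $\nu$, and for each constraint the contribution of the vertices whose home is in that subtree.
There are $|\Lambda|^{\Oh(\log n)}n^{\Oh(1)}$ states.
Let $Y$ be the set of vertices that occur in a conflict.
Every other vertex $v$ has the local label $\sigma(v)$ in all its bags, so $\sigma$ is proper on $G-Y$.

If $\sigma^*$ is a proper $x$-simple solution, let each $\pi_\nu$ be a restriction of $\sigma^*$.
Then $\sigma=\sigma^*$, and every conflict is a link broken by the set $X$ that witnesses simplicity.
So the search succeeds for some decomposition.
\end{proof}

\begin{corollary}\label{cor:split}
Fix $\Lambda$ and $\xi\in(0,1]$.
One can compute in polynomial time a list of triples $(S,\lambda,\mathcal U)$, where $S\subseteq V$, $\lambda\colon S\to\Lambda$, and $\mathcal U$ is a partition of $V\setminus S$ into $\Oh(1/\xi)$ pairwise non-adjacent parts, with the following property.
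For every $x$-simple labeling $\sigma$ and every $Q\subseteq V$ there is a triple in which $\lambda$ differs from $\sigma$ on at most $\xi x$ vertices of $S$, and every part contains at most $\xi|Q|$ vertices of $Q$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:list} with $\delta=\xi$.
Enumerate a decomposition, at most $1/\xi$ of its nodes, and a labeling of their centers.
Let $S$ be the union of the bags of these nodes.
For $v\in S$, take the first chosen node $\nu$ with $v\in\beta(\nu)$ and let $\lambda(v)$ be the label of $c_\nu(v)$.
Removing the chosen nodes leaves $\Oh(1/\xi)$ subtrees.
All bags of a vertex outside $S$ lie in one of them, and this defines $\mathcal U$.

Given $\sigma$ and $Q$, take a decomposition with at most $\xi x$ broken links.
Repeatedly choose a deepest node whose remaining subtree contains the homes of more than $\xi|Q|$ vertices of $Q$, and discard that subtree.
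At most $1/\xi$ nodes are chosen, and the parts are as required.
Label the centers by $\sigma$.
If $\lambda(v)\neq\sigma(v)$, then a link of $v$ is broken on the way from the chosen node to the home of $v$.
\end{proof}

\paragraph*{Separators with Few Centers}
We now prepare the proof of Theorem~\ref{thm:list}.
Let $\ell\colon V\to\mathbb Q_{>0}$ be a length function.
Give each edge $uv$ the length $(\ell(u)+\ell(v))/2$, and let $d$ be the shortest-path metric.
Note that the vertices of a walk with at least one edge have total $\ell$-value at most twice the length of the walk.
Let $m$ be a rational probability measure on $V$, whose values we call \emph{mass}.
For $Z\subseteq V$ and a non-empty set $A\subseteq V$ of centers, define
\[
\cost(Z,A):=\sum_{v\in Z}\frac{m(v)}{\ell(v)}\,d(v,A).
\]
Since $d(v,A)\geq\ell(v)/2$ for $v\notin A$, we have $m(Z\setminus A)\leq2\cost(Z,A)$.

\begin{lemma}\label{lem:separator}
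There is a constant $\gamma=\gamma(h)$ such that for all $\ell$, $m$ and integers $\tau\geq\gamma$ one can compute in polynomial time sets $S$ and $A$ with $|A|\leq\gamma\tau$ and $\cost(S,A)\leq\gamma/\tau$, such that every component of $G-S$ has mass at most $1/2$.
\end{lemma}

Call $Z$ \emph{cheap} if it comes with a set $A$ of $\Oh(\tau)$ centers such that $\cost(Z,A)=\Oh(1/\tau)$, with constants depending only on $h$.
Subsets of cheap sets and unions of at most $h$ cheap sets are cheap.
Lemma~\ref{lem:separator} follows from the next statement.

\begin{lemma}\label{lem:dichotomy}
Let $\tau^2\geq8a+2$, let $D\subseteq V$ be connected, and let $I_1,\dots,I_q$ be non-empty subsets of $D$, where $0\leq q\leq h$.
One can compute in polynomial time a cheap set $Z\subseteq D$ with one of the following outcomes.
\begin{enumerate}
\item We also obtain a non-empty connected set $J\subseteq D$ that meets every $I_i$, and each component of $D\setminus Z$ that meets $J$ has mass at most $1/2$.
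\item Each component of $D\setminus Z$ is disjoint from some $I_i$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:separator}]
Following~\cite{ast}, we maintain a connected set $D$ of mass greater than $1/2$ and sets $H_1,\dots,H_q$, such that $H_1,\dots,H_q,D$ are the branch sets of a clique minor.
In particular, $q\leq h-2$.
We also maintain that $N(D)\subseteq\bigcup_iH_i$, and that each $N(D)\cap H_i$ is contained in a single set returned by Lemma~\ref{lem:dichotomy}.
Initially $D=V$ and $q=0$.

Apply Lemma~\ref{lem:dichotomy} with $I_i:=N(H_i)\cap D$.
If all components of $D\setminus Z$ have mass at most $1/2$, return the cheap set $S:=N(D)\cup Z$.
Otherwise let $D'$ be the component of mass greater than $1/2$.
In the first outcome, $J$ avoids $D'$.
Let $E$ be the component of $D\setminus D'$ that contains $J$, and make $E$ a new branch set.
In the second outcome, $D'$ avoids some $I_i$.
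Let $E$ be the union of the components of $D\setminus D'$ that meet $I_i$, and add $E$ to $H_i$.

In both cases, replace $D$ by $D\setminus E$ and discard the branch sets that have no neighbor in it.
The new set $D$ contains $D'$ and is connected, because every component of $D\setminus D'$ has a neighbor in $D'$.
A vertex of $E$ with a neighbor in the new set $D$ has that neighbor in $D'$, so it lies in $Z$.
In the second case the old set $H_i$ has no such neighbor, as $I_i\subseteq E$.
Thus the invariants are kept, and $D$ has become smaller.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dichotomy}]
In this proof, distances and neighborhoods are taken in $G[D]$.
This can only overestimate costs.
We use the following fact twice.
\begin{itemize}
\item[$(*)$] Let $U\subseteq D$ and $f,g\colon D\to\mathbb Q$ with $g\geq0$, such that $f_\theta:=f+\theta g$ is $2$-Lipschitz for all $\theta\in(0,1)$.
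Then we can find $\theta\in(0,1)$ and $Z\subseteq U$ with $\sum_{v\in Z}m(v)g(v)/\ell(v)\leq2m(U)$, such that $Z$ contains an end of every edge $uv$ of $G[U]$ with $f_\theta(u)<0\leq f_\theta(v)$.
\end{itemize}
Indeed, put $Z:=\{v\in U:|f_\theta(v)|\leq\ell(v)\}$.
Such an edge satisfies $|f_\theta(u)|+|f_\theta(v)|\leq\ell(u)+\ell(v)$, so it has an end in $Z$.
For uniformly random $\theta$ we have $g(v)\Pr[v\in Z]\leq2\ell(v)$, so the bound holds in expectation.
There are only $\Oh(n)$ different sets $Z$ to try.

Call a vertex \emph{large} if its mass exceeds $\tau^{-2}$.
Let $\tilde m(v):=\min\{m(v),\tau^{-2}\}$ and $m_0:=(4a+1)\tau^{-2}\leq1/2$.
For $x\in D$, let $r(x)\geq0$ be the least radius for which the ball $O_x:=\{v:d(x,v)\leq r(x)\}$ satisfies $\tilde m(N[O_x])\geq m_0$ or $O_x=D$.
We say that $x$ is joined by a \emph{hop} to each vertex of $N[O_x]$.
Hops are undirected, and every edge is a hop.
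Let $\varphi_i(v)$ be the least number of hops from $I_i$ to $v$.

\medskip\noindent
\emph{Case 1: some vertex $v_0$ has $\varphi_i(v_0)<6\tau$ for all $i$.}
Consider a hop $xy$ with $y\in N[O_x]$, and choose $p\in O_x$ with $y\in N[p]$.
Replace the hop by a shortest path from $x$ to $p$, followed by $y$.
We construct a set $Z_{xy}$ with $\Oh(1)$ centers and cost $\Oh(\tau^{-2})$, such that every component of $D\setminus Z_{xy}$ that meets this walk has mass at most $m_0$.

Let $O:=\{v:d(x,v)<d(x,p)\}$.
By the minimality of $r(x)$ we have $\tilde m(N[O])<m_0$.
In particular, $N[O]$ contains at most $4a$ large vertices.
Apply $(*)$ to the other vertices of $N[O]$, with
\[
f_\theta(v):=d(x,v)-d(x,p)+\theta\,d(v,p).
\]
This gives a set of cost at most $2m_0$ with the single center $p$.
We obtain $Z_{xy}$ by adding $p$, $y$ and the large vertices of $N[O]$, each as its own center.
The function $f_\theta$ is negative on the shortest path except at $p$, and it is negative only within $O$.
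So $Z_{xy}$ meets every edge that leaves $\{f_\theta<0\}$.
A component of $D\setminus Z_{xy}$ that meets the walk therefore lies in $O$ and has no large vertex.
Its mass is less than $m_0$.

Connect $v_0$ to every $I_i$ by fewer than $6\tau$ hops.
Let $J$ consist of $v_0$ and the corresponding walks.
Let $Z$ consist of $v_0$, as its own center, and the corresponding $\Oh(\tau)$ sets $Z_{xy}$.
This is the first outcome.

\medskip\noindent
\emph{Case 2: every vertex $v$ has $\varphi_i(v)\geq6\tau$ for some $i$.}
It suffices to find, for each $i$, a cheap set that meets all paths from $I_i$ to $\{\varphi_i\geq6\tau\}$.
The union of these sets gives the second outcome.
Fix $i$, write $\varphi:=\varphi_i$, and assume that $\{\varphi\geq6\tau\}$ is non-empty.
Then no ball $O_x$ equals $D$, so $\tilde m(N[O_x])\geq m_0$ for all $x$.

Choose $j\in\{0,6,\dots,6(\tau-1)\}$ such that $U^+:=\{j-1\leq\varphi\leq j+4\}$ has mass at most $1/\tau$.
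Let $U:=\{j\leq\varphi\leq j+3\}$, $P:=\{\varphi\leq j\}$ and $Q:=\{\varphi\geq j+3\}$.
Apply $(*)$ with $f(v):=-d(v,Q)$ and $g(v):=d(v,P)+d(v,Q)$.
The function $f_\theta$ is negative on $P$ and positive on $Q$.
Hence every edge $uv$ with $f_\theta(u)<0\leq f_\theta(v)$ lies in $U$, and the resulting set $Z$ meets all paths from $P$ to $Q$.

To choose centers, scan the vertices $x\in U$ by non-decreasing $r(x)$.
Put $x$ into $A$ if $O_x$ is disjoint from the balls chosen so far.
Then $d(v,A)\leq2r(v)$ for all $v\in U$.
Moreover $r(v)\leq g(v)$, since $O_v$ is within one hop of $v$ and cannot meet both $P$ and $Q$.
Thus $\cost(Z,A)\leq4/\tau$.

It remains to bound $|A|$.
The chosen balls are connected and disjoint, and their closed neighborhoods lie in $U^+$.
Contract each of them independently with probability $1/2$.
In the resulting minor, give the weight $\tilde m(y)$ to each edge between a contracted ball and an uncontracted vertex $y$.
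An orientation with out-degrees at most $2a$ shows that the total weight is at most $2a\tau^{-2}$ per contracted ball, plus $2a\,m(U^+)$.
Each pair $x\in A$, $y\in N(O_x)$ yields such an edge with probability at least $1/4$.
Taking expectations gives $\sum_{x\in A}\tilde m(N(O_x))\leq4a\tau^{-2}|A|+8a/\tau$.
Adding the balls themselves, we obtain
\[
(4a+1)\tau^{-2}|A|\;\leq\;\sum_{x\in A}\tilde m(N[O_x])\;\leq\;4a\tau^{-2}|A|+(8a+1)/\tau .
\]
So $|A|\leq(8a+1)\tau$, and $Z$ is cheap.
\end{proof}

\paragraph*{The Decompositions}
We apply Lemma~\ref{lem:separator} recursively.
To keep centers from accumulating, each boundary vertex remembers a walk to its center, and we redirect the walk whenever a new separator meets it.

\begin{proof}[Proof of Theorem~\ref{thm:list}]
Let $\delta':=\delta/11$.
We first fix a length function $\ell$ and construct one decomposition in which the distances between the ends of the links sum to at most $3\delta'\ell(V)$.
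Its tree is the complete binary tree with levels $0,\dots,\Delta$, where $\Delta:=2\lceil\log_{5/4}n\rceil$.
Put $\tau:=\lceil50\gamma\Delta/\delta'\rceil$.

\medskip\noindent\emph{The recursion.}
A node $\nu$ receives sets $\partial\subseteq R\subseteq V$ and, for each $v\in\partial$, a walk in $G$ that starts at $v$, called its \emph{thread}.
The root receives $R=V$ and $\partial=\emptyset$.
Let $B$ be the set of last vertices of the threads, and let $L_\nu$ be their total length.
A leaf gets the bag $R$ and the identity map.

At an inner node, let $w(x):=0$ for $x\in B$.
For any other $x\in V$, let $w(x)$ be the number of threads that contain $x$, plus one if $x\in R\setminus\partial$.
Then
\[
\Omega:=\sum_{x\in V}w(x)\ell(x)\leq\ell(R\setminus\partial)+2L_\nu .
\]
Let $\mu$ be the uniform probability measure on $R$ at even levels and on $B$ at odd levels, or any probability measure if that set is empty.
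Apply Lemma~\ref{lem:separator} to the whole graph $G$ with $m:=\frac1{10}w\ell/\Omega+\frac9{10}\mu$, or with $m:=\mu$ if $\Omega=0$.
This gives $S$ and $A$.
Group the components of $G-S$ into two sets $G_1,G_2$ of mass at most $2/3$ each.

Define $\beta(\nu):=\partial\cup(R\cap S)$, and give each vertex of $\beta(\nu)\setminus\partial$ a thread of length zero.
If a thread meets $S$, cut it off at its first vertex $x\in S$.
Unless $x\in B$, continue it from $x$ along a shortest path to $A$.
Let $c_\nu(v)$ be the last vertex of the resulting thread of $v$.
The child $\nu_i$ receives $R_i:=R\cap(G_i\cup S)$, the set $\partial_i:=\beta(\nu)\cap R_i$, and the threads of $\partial_i$.

Every edge of $G[R]$ is passed to a child.
A vertex follows a single path down the tree until it first enters a bag, and from then on it is in the bag of every node that receives it.
So we obtain a centered decomposition.

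\medskip\noindent\emph{The number of centers.}
We have $\mu((G_i\cup S)\setminus A)\leq\frac{10}9(\frac23+\frac{2\gamma}\tau)\leq\frac45$.
The threads passed to $\nu_i$ end in $A\cup(B\cap(G_i\cup S))$.
Thus $|B|$ grows by at most $\gamma\tau$ at an even level and is replaced by at most $\frac45|B|+\gamma\tau$ at an odd level.
So $|B|=\Oh(\tau)$ throughout, and the centers of an inner node lie in $A\cup B$.
Similarly, $|R|$ never grows and is replaced by at most $\frac45|R|+\gamma\tau$ at an even level.
So $|R|=\Oh(\tau)$ at the leaves.

\medskip\noindent\emph{The length of the links.}
Let $\alpha_\nu$ and $\omega_\nu$ be the total lengths added to and removed from the threads at an inner node $\nu$.
Then
\[
\alpha_\nu\leq\sum_{x\in S}w(x)d(x,A)\leq10\gamma\Omega/\tau .
\]
A thread that goes to both children starts in $S$, so all of its length is newly added.
Hence
\begin{equation}\label{eq:threads}
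L_{\nu_1}+L_{\nu_2}\leq L_\nu-\omega_\nu+2\alpha_\nu .
\end{equation}
Suppose that the total length added above some level is at most $\ell(V)$.
The sets $R\setminus\partial$ on that level are disjoint, so by~\eqref{eq:threads} its values $\Omega$ sum to at most $5\ell(V)$.
The level therefore adds at most $50\gamma\ell(V)/\tau\leq\delta'\ell(V)/\Delta$.
By induction, $\sum_\nu\alpha_\nu\leq\delta'\ell(V)$.

The links between a node $\nu$ and its parent have total distance at most $\alpha_\nu+\omega_\nu$ if $\nu$ is an inner node, and at most $L_\nu$ if it is a leaf.
Summing~\eqref{eq:threads} over the tree shows that all this adds up to at most $3\sum_\nu\alpha_\nu\leq3\delta'\ell(V)$, as claimed.

\medskip\noindent\emph{The list.}
We pass from lengths to congestion by multiplicative weights, as in R\"acke's work on cut-based decompositions~\cite{raecke}.
Join the ends of each link by a shortest path, and let $k(x)$ count the paths that contain $x$.
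Then $\sum_xk(x)\ell(x)\leq6\delta'\ell(V)$ and $k(x)\leq\rho:=n2^{\Delta+1}$, which is polynomial in $n$.
Start with $\ell\equiv1$ and run $N:=\lceil\rho\ln n/\delta'\rceil$ rounds.
In each round, add the decomposition for the current $\ell$ to the list and multiply each $\ell(x)$ by $1+k(x)/\rho$.
Let $\bar k(x)$ be the average of $k(x)$ over the rounds.
At the end,
\[
2^{N\bar k(x)/\rho}\leq\ell(x)\leq\ell(V)\leq n\,e^{6\delta'N/\rho},
\]
so $\bar k(x)\leq7\delta'/\ln2\leq\delta$.
A set $X$ breaks a link only if it meets its path.
On average over the list, it thus breaks at most $\delta|X|$ links.
\end{proof}

\section{Approximation Proof}\label{sec:proof}
We use the constants
\[
K:=2\bigl(1+4a+2a(a+4^a)\bigr),\qquad
\eta:=\frac{\eps}{8(K+1)},\qquad
W:=\Bigl\lceil\frac{2(K+1)}\eta\Bigr\rceil,\qquad
M:=2^W .
\]
Note that $16\eta\leq\eps\leq1$.

Suppose that $Z$ is a smallest set with $\td(G-Z)\leq t$.
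Then $|Z\cap C|\leq|N(C)|$ whenever $\td(C)\leq t$, since otherwise we could exchange $Z\cap C$ for $N(C)$.
Our algorithm computes sets with a relaxed form of this property.

\begin{definition}
A \emph{$t$-marker} is a set $Z_t\subseteq V$, given with a forest for $V\setminus Z_t$ of height at most $(1+\eps)t$, such that $|Z_t\cap C|\leq K|N(C)|$ for every $C\subseteq V$ with $\td(C)\leq t$.
\end{definition}

We prove the following two statements.

\begin{lemma}\label{lem:search}
There is an algorithm that is given markers $Z_0,\dots,Z_t$, a set $U\subseteq V$ and integers $b\geq1$ and $z$, and runs in time polynomial in $n+t+b$.
It either fails or returns a set $C'$ with
\[
|N(C')|\leq(1+\eta)b\qquad\text{and}\qquad|C'\cap U|\geq z-\eta b,
\]
together with a forest for $C'$ of height at most $(1+\eps)t+8\eta b$.
It does not fail if some set $C$ satisfies $\td(C)\leq t$, $|N(C)|\leq b$ and $|C\cap U|\geq z$.
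\end{lemma}

\begin{lemma}\label{lem:next}
Given markers $Z_0,\dots,Z_{t-1}$, where $1\leq t\leq n$, one can compute a $t$-marker in polynomial time.
\end{lemma}

The main result follows at once from the second of them.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The set $Z_0:=V$ is a $0$-marker.
Compute $Z_1,Z_2,\dots$ by Lemma~\ref{lem:next}, stop at the first $t$ with $Z_t=\emptyset$, and return its forest.
For $t=\td(G)$, the choice $C=V$ gives $|Z_t|\leq K|N(V)|=0$.
So we stop at some $t\leq\td(G)$.
\end{proof}

\paragraph*{Computing the Next Marker}
We derive Lemma~\ref{lem:next} from Lemma~\ref{lem:search} by local search.
The analysis looks at sets some way down in an optimal forest.
Their treedepth is less than $t$, and the difference absorbs the error $8\eta b$.

\begin{proof}[Proof of Lemma~\ref{lem:next}]
We maintain a set $Z$, initially $V$, and a forest for $V\setminus Z$ of height at most $(1+\eps)t$.
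An \emph{improvement} is a set $C'$ with a forest of height at most $(1+\eps)t$ and with $|Z\cap C'|>|N(C')|$.
Given one, we replace $Z$ by the smaller set $(Z\setminus C')\cup N(C')$.
Its complement consists of $C'$ and a subset of the old complement that is not adjacent to $C'$, so the forest can be updated.
We look for improvements in two ways.
\begin{enumerate}
\item For each $b\in\{1,\dots,n\}$ with $\lceil b/K\rceil\leq t$, run Lemma~\ref{lem:search} with $t-\lceil b/K\rceil$ in place of $t$, with $U:=Z$ and $z:=2b$.
Any output is an improvement, since $8\eta b\leq b/K$ and $2-\eta>1+\eta$.
\item For each set $B'$ of at most $K$ vertices, each component $D$ of $G-B'$ and each $v\in D$, run Lemma~\ref{lem:search} with $t-1$ in place of $t$, with $b:=K+1$, $U:=D\setminus\{v\}$ and $z:=|U|$.
Any output contains $U$, since $\eta b<1$.
By deleting $v$ first, we then get a forest for $D$ of height at most $1+(1+\eps)(t-1)+\eps=(1+\eps)t$.
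For each $B'$, test whether the union of all components for which some run succeeds is an improvement.
\end{enumerate}
After at most $n$ improvements, neither search finds another.
We show that $Z$ is then a $t$-marker.

Write $\zeta(D):=|Z\cap D|$.
Let $F$ be a forest for a set $C$, of height at most $t$, in which every $F_v$ is connected.
Define
\[
X:=\{v\in C:\zeta(F_v)\geq K\cdot\operatorname{depth}(v)\}.
\]
This set is closed under taking ancestors.
Let each $v\in X$ spread one unit of charge evenly over $Z\cap F_v$.
If a vertex is charged by $i$ vertices, then the deepest of them has depth $i$, so each of them sends at most $1/(Ki)$.
Hence $|X|\leq\zeta(C)/K$.

Let $B:=X\cup N(C)$.
The maximal subtrees of $F$ that avoid $X$ partition $C\setminus X$, and they are components of $G-B$.
Let $D=F_v$ be one of them, let $i$ be the depth of $v$, and let $b:=|N(D)|$.
Then $\zeta(D)<Ki$ and $\td(D)\leq t-(i-1)$.

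If $b>K$, then $\zeta(D)<2b$.
Otherwise $i>2b/K>b/K+1$, so $i-1\geq\lceil b/K\rceil$ and the first search would succeed.
If $b\leq K$, consider all the maximal subtrees with the same neighborhood $B':=N(D)$.
Each is a component of $G-B'$, and the second search succeeds on it when $v$ is its root.
So together they contain at most $|B'|$ vertices of $Z$.

We now apply Observation~\ref{obs:sparse}.
We count the subtrees with $b\geq2a$ individually, and the others by their neighborhoods.
This gives
\[
\zeta(C)\leq|X|+4a|B|+2a(a+4^a)|B|\leq\frac K2|B|\leq\frac{\zeta(C)}2+\frac K2|N(C)|,
\]
and so $\zeta(C)\leq K|N(C)|$.
\end{proof}

\paragraph*{Plans and Types}
It remains to prove Lemma~\ref{lem:search}.
Fix its input and let $\kappa:=t+b$.
A \emph{scale} is a number $T=bM^j\leq\kappa$ with $j\in\mathbb N_0$.
A set $C$ is a \emph{$T$-piece} if $|N(C)|\leq T$ and $\td(C)\leq\kappa-T$.
The height we aim for at scale $T$ is
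\[
\Psi(T):=(1+\eps)(\kappa-T)+8\eta T .
\]

Think of a $T$-piece as what is left on one branch at time $T$, when everything must be deleted by time $\kappa$.
We describe its forest between the times $T$ and $MT$ by a labeling with constantly many labels.
Time is rounded for this purpose, as is also done for weighted tree search in~\cite{dkuz}.
Subtrees with few marker vertices need no description, since the markers provide forests for them.
The subtrees that remain at time $MT$ are pieces of the next scale.

At scale $T$, the \emph{checkpoints} are the numbers $2^iT$ for $1\leq i\leq W$.
The \emph{ticks} are the checkpoints and the numbers $T+j\lceil\eta T\rceil\leq MT$ for $j\in\mathbb N_0$.
There are at most $M/\eta+W+1$ ticks.
For an integer $y\in[T,MT]$, let $\langle y\rangle$ be the largest tick not exceeding $y$.
Then $y-\langle y\rangle\leq\lceil\eta T\rceil-1<\eta T$.

\begin{definition}
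A \emph{plan} at scale $T$ is a rooted tree $P$ whose nodes are \emph{blocks} or \emph{bins}.
The root is a block, and bins have no children.
Each block $p$ has an integer \emph{time} $T(p)\leq\min\{\kappa,MT\}$.
The root has time $T$.
Every other block has a larger time than its parent, with no checkpoint strictly in between.
One bin at the root is the \emph{outer} bin.
Any other bin is \emph{open} if its parent has time $MT$, and \emph{closed} otherwise.

We write $p\preceq p'$ if $p$ equals $p'$ or is an ancestor of it, and we call comparable nodes compatible.
A labeling $\sigma\colon V\to P$ \emph{fits} $P$ if the following bounds hold.
\begin{itemize}
\item[(F1)] The root labels at most $T$ vertices. A block $p'$ with parent $p$ labels at most $T(p')-T(p)$ vertices.
\item[(F2)] A closed bin with parent $p$ labels at most $2\eta T$ vertices of $Z_{\kappa-\langle T(p)\rangle}$.
\end{itemize}
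Let $\In(\sigma)$ be the set of vertices labeled by neither the root nor the outer bin.
For a block $p$ whose time is a checkpoint, let
\[
Q(\sigma,p):=\{v\in V:\sigma(v)\preceq p\}\;\cup\;\{v\in Z_{\kappa-T(p)}:\sigma(v)\succ p\}.
\]
\end{definition}

All times lie in $[b,\kappa]$, so only the given markers $Z_0,\dots,Z_t$ occur.

\begin{lemma}\label{lem:plan}
There is a constant $s=s(h,\eps)$ such that every $T$-piece $C$ has a plan $P$ with at most $s$ nodes and a labeling $\sigma$ with the following properties.
\begin{enumerate}
\item It is proper and $sMT$-simple, it fits $P$, and $\In(\sigma)=C$.
\item For every open bin $q$, the set $\sigma^{-1}(q)$ is an $MT$-piece.
\item For every block $p$ whose time is a checkpoint, $|Q(\sigma,p)|\leq(K+1)T(p)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a forest $F$ for $C$ of height at most $\kappa-T$.
Give each vertex $v$ the time $T(v):=T+\operatorname{depth}(v)$, and add a virtual root of time $T$.
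The proper descendants of a vertex of time $y$ form a set with treedepth at most $\kappa-y$ and with at most $y$ neighbors.
This includes the virtual root.
By the marker property,
\begin{equation}\label{eq:few}
\text{a vertex of time $y$ has at most $Ky$ proper descendants in $Z_{\kappa-y}$.}
\end{equation}

Call $v\in C$ \emph{heavy} if $T(v)\leq MT$ and $|F_v\cap Z_{\kappa-\langle T(v)-1\rangle}|>\eta T$.
The \emph{trunk} consists of the virtual root and all heavy vertices whose ancestors in $F$ are heavy.
Let $y<y'$ be consecutive ticks, and let $u$ be a trunk vertex of time $y$.
By~\eqref{eq:few}, at most $KM/\eta$ pairwise incomparable descendants of $u$ with times in $(y,y']$ are heavy.
So from one tick to the next, the number of leaves of the trunk grows by a factor of at most $KM/\eta$.
The trunk therefore has a bounded number of leaves.

Cut the trunk into paths, above and below every vertex whose time is a tick, and below every vertex with several children in the trunk.
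These boundedly many paths are the blocks, arranged as in the trunk.
Each block labels its own vertices and takes the time of its lowest vertex.
The block of the virtual root labels $N(C)$, and the outer bin labels $V\setminus N[C]$.
This gives (F1).

The remaining vertices form subtrees $F_v$ whose roots have their parents in the trunk.
Consider those attached to a block $p$.
If $T(p)=MT$, put them all into one open bin below $p$.
They form an $MT$-piece.
Otherwise let $y:=\langle T(p)\rangle$.
All times on the path of $p$ are rounded to $y$, so each attached subtree has at most $\eta T$ vertices in $Z_{\kappa-y}$.
Together they have at most $KMT$ such vertices, by~\eqref{eq:few} for their common ancestor of time $y$.
We can thus pack them greedily into at most $KM/\eta+1$ closed bins below $p$ that satisfy (F2).

The size of $P$ is now bounded by a constant $s$.
The labeling is proper because $F$ is an elimination forest.
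At most $sMT$ vertices are labeled by blocks, and distinct bins are incompatible, so it is $sMT$-simple.
A block whose time is a checkpoint consists of a single vertex.
The third property therefore follows from (F1) and~\eqref{eq:few}.
\end{proof}

Labelings that are found for consecutive scales need not agree with each other.
We record enough information to be able to pass from one to the other.
Let $\xi:=\eta/(4s^2(K+1)M)$.
A \emph{splitting} for a plan $P$ is a tuple $(S,\lambda,V_1,\dots,V_W)$ that arises from a triple of Corollary~\ref{cor:split}, for the label set $P$ and this $\xi$, by distributing the parts among $V_1,\dots,V_W$.
We call $S,V_1,\dots,V_W$ its \emph{cells}.

\begin{definition}
A \emph{type} $\Theta$ at scale $T$ consists of a plan $P$ with at most $s$ nodes, a splitting for $P$, and \emph{quotas}.
For each bound in (F1) and (F2) there is one quota per cell, and these are non-negative integers whose sum is at most that bound.
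A labeling $\sigma$ \emph{has type $\Theta$} if the following hold.
\begin{itemize}
\item[(T1)] In each cell, each count in (F1) and (F2) is at most its quota.
\item[(T2)] It differs from $\lambda$ on at most $\eta T$ vertices of $S$.
\item[(T3)] For $1\leq i\leq W$ and each block $p$ of time $2^iT$, we have $|Q(\sigma,p)\cap V_i|\leq\eta T(p)$.
\end{itemize}
A \emph{realization} of $\Theta$ is a pair $(\sigma,Y)$ with $|Y|\leq\eta T$, where $\sigma$ has type $\Theta$ and is proper on $G-Y$.
A \emph{solution} of $\Theta$ is a realization together with a forest of height at most $\Psi(MT)$ for $\sigma^{-1}(q)$, for every open bin $q$.
\end{definition}

There are polynomially many types, and having a given type is expressed by a bounded number of counting constraints.

\begin{lemma}\label{lem:type}
The labeling $\sigma$ of Lemma~\ref{lem:plan} has some type with plan $P$.
\end{lemma}
\begin{proof}
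Let $Q$ be the union of the sets $Q(\sigma,p)$, so that $|Q|\leq s(K+1)MT$.
Take the triple that Corollary~\ref{cor:split} provides for $\sigma$ and $Q$.
It satisfies (T2), as $\xi sMT\leq\eta T$.
Assign its parts independently and uniformly to $V_1,\dots,V_W$.
For a block $p$ of time $2^iT$, the number $|Q(\sigma,p)\cap V_i|$ has mean at most $(K+1)T(p)/W\leq\eta T(p)/2$.
Its variance is at most $\xi|Q|$ times its mean.
By Chebyshev's inequality, (T3) fails for $p$ with probability at most $2\xi|Q|/(\eta T(p))\leq1/(2s)$.
So some assignment satisfies (T3) for all $p$.
Take the actual counts of $\sigma$ as quotas.
\end{proof}

\paragraph*{Switching Between Realizations}
The next lemma is the central step.
It shows that one solution of a type serves all realizations of that type.
We start by following the given realization, and at the $i$-th checkpoint we switch to the solution within the cell $V_i$.
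Each switch costs only a small fraction of the time that has elapsed.

\begin{lemma}\label{lem:switch}
Given a realization $(\sigma,Y)$ and a solution $(\sigma',Y')$ of the same type at scale $T$, one can compute in polynomial time a forest for $\In(\sigma)$ of height at most $\Psi(T)$.
\end{lemma}
\begin{proof}
First delete $Y^*:=Y\cup Y'\cup\{v\in S:\sigma(v)\neq\sigma'(v)\}$, which has at most $4\eta T$ vertices by (T2).
From now on we work in $G-Y^*$.
For $0\leq i\leq W$, let $\sigma_i$ agree with $\sigma'$ on $V_1\cup\dots\cup V_i$ and with $\sigma$ elsewhere.
Then $\sigma_0=\sigma$ and $\sigma_W=\sigma'$.
Every edge lies within some set $S\cup V_j$, on which $\sigma_i$ equals $\sigma$ or $\sigma'$.
So $\sigma_i$ is proper.
By (T1) it also satisfies (F1) and (F2).

For a block $p$, let $i(p)$ be the number of checkpoints not exceeding $T(p)$.
Let $D(p)$ be the set of vertices whose label under $\sigma_{i(p)}$ is a proper descendant of $p$ other than the outer bin.
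For the root this set is $\In(\sigma)\setminus Y^*$.
We describe recursively how to erase a subset of $D(p)$.
Since $\sigma_{i(p)}$ is proper, the set falls into non-adjacent parts, one for each child $p'$ of $p$.
We treat them side by side.

\medskip\noindent\emph{The child $p'$ is a closed bin.}
Delete the at most $2\eta T$ vertices of the part that lie in $Z_{\kappa-\langle T(p)\rangle}$, and use the forest of that marker for the rest.
As $T(p)-\langle T(p)\rangle<\eta T$, this takes height at most $(1+\eps)(\kappa-T(p))+4\eta T$.

\medskip\noindent\emph{The child $p'$ is an open bin.}
Then $i(p)=W$, so the part is contained in $\sigma'^{-1}(p')$.
Use the forest of height at most $\Psi(MT)$ from the solution.

\medskip\noindent\emph{The child $p'$ is a block.}
Delete the at most $T(p')-T(p)$ vertices that $\sigma_{i(p)}$ labels by $p'$.
If $T(p')$ is not a checkpoint, the rest is contained in $D(p')$ and we recurse.
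Otherwise $T(p')=2^iT$ with $i=i(p)+1$.
In this case we also delete
\[
V_i\cap\bigl(Q(\sigma,p')\cup Q(\sigma',p')\bigr),
\]
which by (T3) has at most $2\eta T(p')$ vertices.
We recurse on the remaining vertices that lie in $D(p')$.
Let $R$ be the set of the other remaining vertices of the part.

Each $v\in R$ satisfies $\sigma_{i-1}(v)\succ p'$ but not $\sigma_i(v)\succ p'$, so it lies in $V_i$.
Since $v\notin Q(\sigma',p')$, its label $\sigma_i(v)=\sigma'(v)$ is incomparable with $p'$, and hence with all descendants of $p'$.
As $\sigma_i$ is proper, $R$ has no neighbor in $D(p')$.
Since $\sigma(v)\succ p'$ and $v\notin Q(\sigma,p')$, we also have $v\notin Z_{\kappa-T(p')}$.
So that marker gives a forest for $R$ of height at most $(1+\eps)(\kappa-T(p'))$.

\medskip
It remains to add up the heights.
The checkpoints up to $T(p)$ sum to at most $2(T(p)-T)$.
So on a branch that has completed the deletions for a block $p$, we have deleted at most
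\[
4\eta T+(1+4\eta)(T(p)-T)
\]
vertices.
If the branch then ends in a set $R$ or in a closed bin, it needs a further height of at most $(1+\eps)(\kappa-T(p))+4\eta T$.
Since $4\eta\leq\eps$, the total is at most $\Psi(T)$.
If it ends in an open bin, the total is at most
\begin{align*}
&4\eta T+(1+4\eta)(M-1)T+(1+\eps)(\kappa-MT)+8\eta MT\\
&\qquad\leq(1+16\eta)(M-1)T+(1+\eps)(\kappa-MT)+8\eta T\;\leq\;\Psi(T).\qedhere
\end{align*}
\end{proof}

We can now finish the proof by dynamic programming over the types.

\begin{proof}[Proof of Lemma~\ref{lem:search}]
We process the scales in decreasing order and store at most one solution per type.
A type with a stored solution is \emph{solved}.

Let $\Theta$ be a type at scale $T$.
Try all ways of choosing a solved type $\Theta_q$ at scale $MT$ for each open bin $q$ of $\Theta$.
There are polynomially many choices.
For each of them we look for a labeling $\sigma$ of type $\Theta$ and labelings $\sigma_q$ of types $\Theta_q$, such that $\sigma^{-1}(q)\subseteq\In(\sigma_q)$ for all $q$.
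Regard these as a single labeling whose labels are tuples, compatible if they are compatible in every coordinate.
All requirements are counting constraints, and the numbers of labels and constraints are bounded.
Run Corollary~\ref{cor:solver} with $x:=2s^2M^2T$ and $\delta:=\eta/(2s^2M^2)$.

If it succeeds, it returns a set $Y$ with $|Y|\leq\eta T$.
Then $(\sigma,Y)$ realizes $\Theta$, and $(\sigma_q,Y)$ realizes $\Theta_q$.
Lemma~\ref{lem:switch}, applied with the stored solution of $\Theta_q$, gives a forest of height at most $\Psi(MT)$ for $\In(\sigma_q)$, and hence for $\sigma^{-1}(q)$.
We store the resulting solution of $\Theta$.

For each $T$-piece $C$, fix a labeling $\sigma_C$ and a type $\Theta_C$ at scale $T$ as in Lemmas~\ref{lem:plan} and~\ref{lem:type}.
We claim that $\Theta_C$ gets solved, and argue by downward induction on the scale.
For each open bin $q$, if there is any, the set $C_q:=\sigma_C^{-1}(q)$ is an $MT$-piece, so $\Theta_{C_q}$ is solved.
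For the choice $\Theta_q:=\Theta_{C_q}$, the labelings $\sigma_C$ and $\sigma_{C_q}$ meet all requirements.
Their tuple is proper.
It is $x$-simple, because $sMT+s\cdot sM^2T\leq x$.
So Corollary~\ref{cor:solver} does not fail, which proves the claim.

Finally, for each solved type at scale $b$, run Corollary~\ref{cor:solver} with $x:=sMb$ and $\delta:=\eta/(sM)$ to look for a realization $(\sigma,Y)$ with $|\In(\sigma)\cap U|\geq z$.
We fail if all these runs fail.
A set $C$ as in the statement is a $b$-piece, so in that case the run for $\Theta_C$ succeeds.
On success we return $C':=\In(\sigma)\setminus Y$.
Then $|C'\cap U|\geq z-\eta b$.
The outer bin is incompatible with all labels used on $C'$, so every vertex of $N(C')$ lies in $Y$ or is labeled by the root.
Hence $|N(C')|\leq(1+\eta)b$.
Lemma~\ref{lem:switch} provides a forest for $C'$ of height at most $\Psi(b)=(1+\eps)t+8\eta b$.
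\end{proof}

\section{Conclusion}\label{sec:conclusion}
Although treedepth is NP-hard on planar graphs, it can be approximated arbitrarily well on them, and on every proper minor-closed class.
The exponent of our running time grows very quickly with $h$ and $1/\eps$, so the algorithm is not practical.

\begin{question}
Can the treedepth of a planar graph be approximated within $1+\eps$ in time $f(\eps)\,n^{\Oh(1)}$?
\end{question}

We used in several places that every vertex has unit cost, most importantly in the second search of Lemma~\ref{lem:next}.

\begin{question}
Does weighted treedepth have a polynomial-time approximation scheme on planar graphs?
\end{question}

Markers can be defined for other width parameters.
Lemma~\ref{lem:switch}, however, relies on separated parts of the graph being handled side by side, which a linear layout does not allow.

\begin{question}
Does pathwidth have a polynomial-time approximation scheme on planar graphs?
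\end{question}

\end{document}
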